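\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\bP{{\bf P}}
\def\cO{{\cal O}}
\def\bK{\bar{K}}
\def\ra{\rightarrow}
\def\Gal{\mbox{Gal}}
\def\Dcr{D_{cris}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\title{Crystalline homotopy theory at $p$ and at infinity:\\
the topology of liftings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reduction of a polarized variety at an unramified good prime larger than its dimension determines its rational homotopy type over every completion of $\Q$, including $\R$. This fails at ramified primes. Nevertheless, the simply connected projective liftings of a given variety of dimension at least three always form finitely many diffeomorphism types.
\end{abstract}

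\section{Introduction}

We fix a prime $p$ and write $k$ for an algebraic closure of ${\bf F}_p$, $W$ for its ring of Witt vectors, $\sigma$ for the Frobenius of $W$, and $K=W[1/p]$. We also fix an algebraic closure $\bK$ and an embedding $\bK\hookrightarrow\C$. A {\em lifting} of a connected smooth projective variety $Y/k$ is a smooth projective scheme $X$ with special fiber $Y$ over the ring of integers of a finite extension of $K$ in $\bK$. Each lifting gives a complex manifold $X(\C)$, and our subject is how much of its topology is determined by $Y$.

Artin and Mazur \cite{AM} showed that $Y$ determines the completion of $X(\C)$ away from $p$. Kim and Hain \cite{KH} attached to $Y$ a crystalline rational homotopy type and compared it with the De Rham homotopy type of a lifting. They deduced that simply connected varieties with the same good reduction, open ones included, have isomorphic rational homotopy groups (\cite{KH}, Corollary 2). In this way one recovers from $Y$ the rational homotopy type of $X(\C)$ over $\Q_\ell$ for $\ell\neq p$, and over $\C$.

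Two places of $\Q$ are missing from this list. At $p$, the \'etale cohomology of a lifting is computed from the Hodge filtration, which varies with the lifting. At infinity there is a more serious difficulty: Charles \cite{Ch} found conjugate varieties with different real cohomology algebras, so that even the whole profinite homotopy type does not determine the real one. Moreover, S.~Li \cite{Li} showed that two liftings can have different Hodge numbers.

Our main result is that both places are nonetheless determined by the reduction when the lifting is unramified and $p$ exceeds the dimension. By a {\em good pair} $(X,D)$ over a ring we mean a smooth projective scheme $X$ with geometrically connected fibers and a relative normal crossing divisor $D$, possibly empty, with smooth components. For a space $U$ and a field $E\supset\Q$, the {\em $E$-homotopy type} of $U$ is the quasi-isomorphism class of Sullivan's algebra of polynomial forms on $U$, tensored with $E$.

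\begin{thm}
Let $(X_1,D_1)$ and $(X_2,D_2)$ be good pairs over $W$ of relative dimension $n<p$ with the same special fiber, and put $U_i=(X_i-D_i)(\C)$.

(a) $U_1$ and $U_2$ have the same $\Q_\ell$-homotopy type for every prime $\ell$, including $\ell=p$.

(b) If some ample line bundle on the special fiber extends to both $X_1$ and $X_2$, then $U_1$ and $U_2$ have the same real homotopy type.
\end{thm}

The condition in (b) holds, for example, if the $X_i$ lie in one projective space and have the same reduction there, if the canonical bundle or its inverse is ample, or if $H^2(Y,\cO_Y)=0$.

\begin{cor}
Let $(X_1,D_1)$ and $(X_2,D_2)$ be good pairs of dimension $n$ over a number field $F$, each with an ample line bundle. Suppose they have isomorphic good reductions, as polarized pairs, at one absolutely unramified prime of residue characteristic greater than $n$. Then for every embedding $F\hookrightarrow\C$ and every place $v$ of $\Q$, the Malcev Lie algebras of $\pi_1(U_1)$ and $\pi_1(U_2)$ are isomorphic over $\Q_v$. If $U_1$ and $U_2$ are simply connected, then $\pi_*(U_1)\otimes\Q_v\simeq\pi_*(U_2)\otimes\Q_v$, compatibly with Whitehead products.
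\end{cor}

For somewhat larger $p$ there is an integral statement. In the language of quadratic forms, it says together with Theorem 1(b) that the cohomology rings of the unramified polarized liftings lie in a single genus.

\begin{thm}
Let $X_1$ and $X_2$ be liftings of $Y$ over $W$, and suppose $p\geq 2\dim Y+2$. Then for every prime $\ell$, including $p$, there is an isomorphism of graded rings
$$H^*(X_1(\C),\Z_\ell)/\mbox{\rm torsion}\ \simeq\ H^*(X_2(\C),\Z_\ell)/\mbox{\rm torsion}$$
respecting Chern classes.
\end{thm}

If ramification is allowed, the liftings of $Y$ need not form a bounded family. Already for a K3 surface their polarizations can have arbitrarily large minimal degree. The following result has no hypothesis on $p$, on ramification, or on polarizations.

\begin{thm}
As $X$ runs over all liftings of $Y$, the graded rings $H^*(X(\C),\Z)$ with their Chern classes fall into finitely many isomorphism classes. If $\dim Y\geq3$, those $X(\C)$ which are simply connected fall into finitely many diffeomorphism types.
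\end{thm}

Finally, the hypothesis on ramification in Theorem 1 cannot be dropped, however large $p$ is.

\begin{thm}
For every $p$ there is a polarized variety of dimension $30$ over $k$ with two simply connected polarized liftings whose real cohomology algebras are not isomorphic.
\end{thm}

The key point in Theorems 1 and 2 is that the Hodge filtrations of two unramified liftings differ by a unipotent automorphism of the crystalline cohomology {\em algebra} (Proposition 1). We derive this from Wintenberger's splitting \cite{Wi1}. It uses the crystalline lattice, and not only the isocrystal. The passage to $\R$ is by polar decomposition, an argument familiar from the theory of polarizations on Tannakian categories (\cite{DM}, \S4). The passage to $\Q_p$ uses the description by Rapoport--Zink \cite{RZ} and Wintenberger \cite{Wi2} of the torsor between \'etale and crystalline cohomology. A prototype for such place-by-place comparisons is Kottwitz's treatment of abelian varieties with endomorphisms (\cite{Ko}, \S8). The idea of combining Wintenberger's splitting with Wach modules, used for Theorem 2, is due to Dorat \cite{Do}. Theorem 3 ends with an application of Sullivan's finiteness theorem \cite{Su}, and Theorem 4 follows Voisin \cite{Vo} and Charles in recording an endomorphism of an abelian variety in a cohomology ring.

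Some natural questions are not settled here. We do not prove that the homotopy types in Theorem 1 agree over $\Q$ itself. What remains is an everywhere locally trivial torsor under a linear algebraic group, and we do not know whether it can be nontrivial. We also do not know whether the common polarization in Theorem 1(b) is necessary, or whether Theorem 2 extends from cohomology rings to $p$-completed homotopy types.

\section{Review of the Gysin model and its realizations}

A {\em tensor structure} over a commutative ring is a finite free module $V$ with a finite indexed family of linear maps $V^{\otimes a}\ra V^{\otimes b}$, called its tensors. Isomorphisms are required to commute with the tensors. A grading or filtration of $V$ is {\em compatible} if the tensors respect the induced gradings or filtrations on tensor powers.

Let $(X,D)$ be a good pair. For a set $J$ of components of $D$, let $D_J$ be their intersection, with $D_\emptyset=X$. Given one of the usual cohomology theories $H$, put $T=H^2(\bP^1)$ and
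$$V=T\oplus\bigoplus_J H^*(D_J).$$
We make $V$ a tensor structure by means of the following maps: the projections onto $T$ and onto each $H^a(D_J)$; the units, cup products and restriction maps; and the Gysin and trace maps
$$H^a(D_J)\otimes T\ra H^{a+2}(D_{J-\{j\}}),\qquad H^{2d}(D_J)\ra T^{\otimes d},\quad d=\dim D_J.$$
When an ample line bundle $L$ is given we add the map $c_1(L):T\ra H^2(X)$, and speak of the {\em polarized} structure. The summand $T$ serves to keep track of Tate twists.

Over $\C$, write $V_B$ for this structure in singular cohomology with rational coefficients. The {\em Gysin model} is the commutative differential graded algebra
$$\bigoplus_J H^{*-|J|}(D_J)\otimes T^{\otimes|J|},$$
with product given by restriction and cup product, and differential the alternating sum of the Gysin maps. It represents the $\Q$-homotopy type of $(X-D)(\C)$ (\cite{Mor}; see \cite{CH}, \S8 for the statement over $\Q$ without nilpotence assumptions). For $D=\emptyset$ this is the formality theorem \cite{DGMS}. As the model is built from the tensors, we obtain:

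\begin{lem}
The $E$-homotopy type of $(X-D)(\C)$ is determined by the isomorphism class of the tensor structure $V_B\otimes E$.
\end{lem}

Now let $(X,D)$ be a good pair over $W$. For $\ell\neq p$, smooth proper base change identifies $V_B\otimes\Q_\ell$ with the $\ell$-adic structure of the special fiber. Let $M$ be the structure defined by the crystalline cohomology of the special fiber, modulo torsion. It carries a Frobenius $\varphi$. The isomorphism between crystalline and De Rham cohomology \cite{BO} gives $M_K$ a compatible Hodge filtration $F$, and the comparison theorems give isomorphisms of tensor structures
\begin{equation}
M\otimes_W\C\simeq V_B\otimes\C,\qquad M_K\simeq\Dcr(V_B\otimes\Q_p).
\end{equation}
Both respect filtrations, and the second respects $\varphi$ (\cite{FM}, \cite{Fa}).

Put $F^iM=M\cap F^i$. One calls $M$ {\em strongly divisible} for $F$ if
$$M=\sum_i p^{-i}\varphi(F^iM).$$
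For a smooth proper $W$-scheme of relative dimension less than $p$, every De Rham cohomology group is a Fontaine--Laffaille module (\cite{FM}, \S II.2; \cite{Ka}, \S II.2), so its torsion-free quotient is strongly divisible. Thus our $M$ is strongly divisible when $n<p$.

\section{Algebraic prerequisites: filtrations and forms}

Let $M$ be any strongly divisible lattice and $M=\bigoplus M_i$ a grading which splits $F$, in the sense that $F^iM=\bigoplus_{j\geq i}M_j$. We write $\mu(t)$ for the operator equal to $t^i$ on $M_i$, and also use $\mu$ as a name for the grading. Strong divisibility says exactly that
$$f=\varphi\circ\mu(p)^{-1}$$
is a $\sigma$-linear automorphism of $M$. Therefore
$$M\cap\varphi^{-1}(p^iM)=\bigoplus_j p^{\max(i-j,0)}M_j ,$$
and we recover Mazur's description of the filtration modulo $p$:
\begin{equation}
F^iM/pF^iM=\mbox{the image of $M\cap\varphi^{-1}(p^iM)$ in $M/pM$.}
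\end{equation}

Wintenberger (\cite{Wi1}, \S3) proved that the filtrations of all strongly divisible lattices can be split by gradings which are functorial for filtered maps commuting with $\varphi$, and compatible with tensor products. There is no restriction here on the length of the filtrations.

\begin{prop}
Let $M$ be a tensor structure over $W$ and $\varphi$ a $\sigma$-linear automorphism of $M_K$ commuting with the tensors. Let $F_1,F_2$ be compatible filtrations of $M_K$, for each of which $M$ is strongly divisible. Then they are split by compatible gradings $\mu_1,\mu_2$ of $M$ which define the same increasing filtration. Moreover $F_2=uF_1$ for a unipotent automorphism $u$ of the tensor structure $M$.
\end{prop}

{\em Proof.} Let $M=\bigoplus M_i$ be Wintenberger's grading for $F_1$. It is compatible, because the tensors are morphisms of strongly divisible lattices. Put $C_i=\bigoplus_{j\leq i}M_j$.

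By (2), $F_1^iM$ and $F_2^iM$ have the same image in $M/pM$. Hence $F_2^iM\oplus C_{i-1}\ra M$ is an isomorphism modulo $p$, and so an isomorphism. It follows that the modules
$$M_i'=F_2^iM\cap C_i$$
form a grading of $M$ which splits both $F_2$ and $C$. The induced grading of $M^{\otimes a}$ splits both induced filtrations, so its piece of degree $i$ is again $F_2^i\cap C_i$. The tensors respect $F_2$ and $C$, and therefore they respect this grading.

Let $u$ be the sum of the isomorphisms $M_i\simeq C_i/C_{i-1}\simeq M_i'$. It acts trivially on the graded pieces of $C$, so it is unipotent, and it carries $F_1$ to $F_2$. The map $u^{\otimes a}$ has the same description in terms of the two gradings of $M^{\otimes a}$. Hence $u$ commutes with the tensors.
\bigskip

We emphasize that $u$ need not commute with $\varphi$. The next two propositions show that it suffices for our purposes all the same.

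\begin{prop}
Let $V_1,V_2$ be the polarized structures $V_B$ of two polarized good pairs over $\C$. If there is an isomorphism $V_1\otimes\C\simeq V_2\otimes\C$ respecting the Hodge filtrations, then there is an isomorphism $V_1\otimes\R\simeq V_2\otimes\R$ respecting the Hodge structures.
\end{prop}

{\em Proof.} The Hodge decomposition is a compatible splitting of the Hodge filtration. Passing to associated graded spaces, we therefore get an isomorphism $g:V_1\otimes\C\ra V_2\otimes\C$ which preserves bidegrees. For $\lambda\in\C^*$, multiplication by $\lambda^a$ on each $H^a(D_J)$ and by $\lambda^2$ on $T$ is an automorphism. Composing with one of these, we may suppose that $g$ preserves the standard generator of $T$. Then $g$ preserves the class of $L$ and the integrals over the $D_J$.

The Lefschetz decomposition and these integrals define the usual rational bilinear form $Q$ on each $H^a(D_J)$. We declare the summands of $V_i$ to be orthogonal and the generator of $T$ to have square one. Let $\theta$ be the Weil operator and $c_i$ the complex conjugation of $V_i\otimes\C$. The Hodge--Riemann relations say that
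$$h_i(x,y)=Q(\theta x,c_iy)$$
is a positive definite Hermitian form. By construction $g$ preserves $Q$ and $\theta$.

Put $c'=g^{-1}c_2g$ and $a=c_1c'$. Then $a$ is a linear automorphism of the tensor structure $V_1\otimes\C$ which preserves bidegrees, and
$$h_2(gx,gy)=Q(\theta x,c'y)=h_1(x,ay).$$
Since $h_1$ and $h_2$ are both positive definite, $a$ is diagonalizable with positive eigenvalues. Let $s$ be its positive square root. Then $s^{\otimes r}$ is the positive square root of $a^{\otimes r}$, so $s$ too commutes with the tensors and preserves bidegrees. From $c_1ac_1=a^{-1}$ we get $c_1s=s^{-1}c_1$, and hence
$$c'=c_1s^2=s^{-1}c_1s .$$
Thus $gs^{-1}$ intertwines $c_1$ and $c_2$. It is the required real isomorphism.
\bigskip

For the $p$-adic analogue we recall the following theorem (\cite{Wi2}; it is \cite{RZ}, Proposition 1.20 when the derived group is simply connected). Let $G$ be a connected reductive group over $\Q_p$, $b\in G(K)$, and $\mu$ a cocharacter of $G_K$. Suppose that for every representation $U$ of $G$ the filtered isocrystal $(U_K,b\sigma,F_\mu)$ is admissible. The associated Galois representations give a fiber functor on the representations of $G$, and so a class in $H^1(\Q_p,G)$. Under Kottwitz's identification of this set with the torsion in the Galois coinvariants of $\pi_1(G)$, the class is $\kappa(b)-\mu^\natural$. In particular, {\em it depends only on $b$ and the conjugacy class of $\mu$}.

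\begin{prop}
Let $V_1,V_2$ be tensor structures over $\Q_p$ with crystalline actions of $\Gal(\bK/K)$. Suppose the tensor structures $\Dcr(V_1)$ and $\Dcr(V_2)$ are identified, compatibly with $\varphi$, in such a way that $F_2=uF_1$ for a unipotent automorphism $u$. Then $V_1\simeq V_2$ as tensor structures over $\Q_p$, forgetting the Galois actions.
\end{prop}

{\em Proof.} Let $G$ be the identity component of the automorphism group of $V_1$. A crystalline representation with finite image is unramified, hence trivial, since $k$ is algebraically closed. So the Zariski closure of the Galois image in $GL(V_1)$ is connected and lies in $G$. Every representation $U$ of $G$ thereby becomes a crystalline representation.

By Steinberg's theorem $H^1(K,G)$ is trivial, so the fiber functor $U\mapsto\Dcr(U)$ is isomorphic to $U\mapsto U_K$. Fix an isomorphism. Then $\varphi=b\sigma$ with $b\in G(K)$, and the filtration is given by a cocharacter $\mu$ of $G_K$, as is any exact tensor filtration in characteristic zero. The element $u$ is unipotent, so it lies in $G(K)$. Put $\mu'=u\mu u^{-1}$. Then
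$$(V_{1,K},b\sigma,F_{\mu'})=\Dcr(V_2)$$
is admissible, and so are all the objects obtained from it by sums, duals and tensor products.

Let $U$ be a $G$-stable subspace of such a tensor construction on $V_1$. The cocharacters $\mu$ and $\mu'$ have the same weight on $\det U$. Therefore the Hodge and Newton degrees of $(U_K,b\sigma,F_{\mu'})$ are equal, as they are for $\mu$. A subobject of an admissible filtered isocrystal with this property is admissible, and so is the quotient. Since every representation of $G$ is a subquotient of a tensor construction, $(b,\mu')$ is admissible on all of them.

We obtain a fiber functor $\omega'$ over $\Q_p$ on the representations of $G$, with $\omega'(V_1)=V_2$ as tensor structures. Let $z\in H^1(\Q_p,G)$ be its class. The class attached in the same way to $(b,\mu)$ is trivial by construction. By the theorem recalled above, the image of $z$ in $H^1(\Q_p,G/R_u)$ is trivial, where $R_u$ is the unipotent radical. As $H^1(\Q_p,R_u)$ is trivial, so is $z$. Thus $\omega'$ is isomorphic to the forgetful functor, and $V_2\simeq V_1$.

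\section{Unramified liftings: proof of Theorem 1}

Let $V_1,V_2$ be the structures $V_B$ of the two pairs. In part (b) we use the polarized structures, for line bundles which agree on the special fiber. The components of $D_i$ correspond bijectively to those of its special fiber, so the tensors of $V_1$ and $V_2$ are indexed by the same set. By Lemma 1 it is enough to compare $V_1$ and $V_2$ over each completion of $\Q$.

For $\ell\neq p$, both $V_i\otimes\Q_\ell$ are the $\ell$-adic structure of the special fiber.

The two pairs have the same crystalline structure $(M,\varphi)$, and they give it compatible filtrations $F_1$ and $F_2$. Since $n<p$, the lattice $M$ is strongly divisible for both. Proposition 1 provides a unipotent automorphism $u$ of $M$ with $uF_1=F_2$. By the second isomorphism in (1) and Proposition 3,
$$V_1\otimes\Q_p\simeq V_2\otimes\Q_p,$$
which proves (a). By the first isomorphism in (1), $u$ induces a filtered isomorphism $V_1\otimes\C\simeq V_2\otimes\C$. In the polarized case Proposition 2 then gives
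$$V_1\otimes\R\simeq V_2\otimes\R,$$
which proves (b).
\bigskip

At $p$ and at infinity the proof used only that the structures $(M,\varphi)$ of the two special fibers are isomorphic. For instance, among projective varieties of dimension less than $p$, the real homotopy type of a polarized lifting to $W$ is a function of the integral crystalline cohomology ring with its Frobenius, trace and ample class.

\bigskip
{\em Proof of Corollary 1.} The completion of the maximal unramified extension of the given local field is $K$, and any embedding of $F$ in $\C$ extends to $\bK$. So Theorem 1 applies. The Malcev Lie algebra over $\Q_v$, and in the simply connected case the homotopy Lie algebra over $\Q_v$, are read off from the minimal model of the $\Q_v$-homotopy type \cite{Su}.

\section{The integral cohomology ring: proof of Theorem 2}

For $\ell\neq p$ the assertion is smooth proper base change. To treat $p$, let $n=\dim Y$ and consider the tensor structure
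$$\Lambda_i=(H^*(X_i(\C),\Z_p)/\mbox{torsion})\oplus H^*(\bP^n(\C),\Z_p).$$
Its tensors are the projections onto the homogeneous summands, the units and products of the two rings, and the linear map sending the $j$-th power of the hyperplane class to $c_j(X_i)$. They involve tensor powers of order at most two. Let $M$ be the corresponding crystalline structure, with its filtrations $F_1,F_2$.

It suffices to prove $\Lambda_1\simeq\Lambda_2$. Indeed, an isomorphism multiplies the hyperplane class by an element of $\Z_p^*$. The cyclotomic character of $\Gal(\bK/K)$ is surjective, so we can make this element equal to $1$ by composing with a Galois automorphism.

We use the theory of Wach modules (\cite{Wa}; \cite{Be}, \S\S III.4 and V.2). Let $S=W[[\pi]]$, with $\varphi(\pi)=(1+\pi)^p-1$ and the usual action of $\Gamma=\Gal(K(\mu_{p^\infty})/K)$. Put
$$q=\varphi(\pi)/\pi,\qquad \xi=pq/(q-\pi^{p-1}).$$
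Then $\xi$ is $q$ times a unit, and $\xi\equiv p\pmod{\pi^{p-1}}$. Let $\Omega$ be the completed algebraic closure of $k((\pi))$. There is a Frobenius equivariant embedding $S\ra W(\Omega)$, under which $\xi$ becomes a unit. The facts we need are these.

\smallskip
(i) Lattices $\Lambda$ in crystalline representations correspond to Wach modules $N$ by an equivalence compatible with tensor products. There are natural tensor isomorphisms $(N/\pi N)[1/p]\simeq\Dcr(\Lambda[1/p])$ and $W(\Omega)\otimes_S N\simeq W(\Omega)\otimes_{\Z_p}\Lambda$, compatible with Frobenius.

(ii) Let $M'=\bigoplus M'_j$ be a strongly divisible lattice with a splitting in degrees $0\leq j\leq p-2$, and let $f$ be as in Section 3. Give $N(M')=S\otimes M'$ the Frobenius $1\otimes x\mapsto\xi^j\otimes f(x)$ for $x\in M'_j$. There is a unique commuting semilinear action of $\Gamma$ which fixes $M'$ modulo $\pi^{p-1}$. With this action, $N(M')$ is the Wach module of the lattice which Fontaine and Laffaille \cite{FL} attach to $M'$.

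(iii) In cohomological degrees at most $p-2$, the \'etale cohomology of a smooth proper $W$-scheme is attached to its crystalline cohomology by the Fontaine--Laffaille functor (\cite{FM}, \cite{Fa}).

\begin{lem}
Let $M'$ and $M''$ be as in (ii), and let $t:M'\ra M''$ be a graded map commuting with $\varphi$. Then $1\otimes t$ is a morphism of Wach modules.
\end{lem}

{\em Proof.} It commutes with Frobenius by construction. In homogeneous bases, let $P',P''$ be the matrices of Frobenius and $G',G''$ those of $\gamma\in\Gamma$. Write $G''t-tG'=\pi^{p-1}H$. The commutation relations give
$$H=P''\,\varphi(H)\,q^{p-1}\gamma(P')^{-1}.$$
Since the degrees are at most $p-2$, the matrix $q^{p-1}\gamma(P')^{-1}$ has entries in $qS$. Iterating, the entries of $H$ lie in every power of the maximal ideal of $S$. So $H=0$.
\bigskip

Take the compatible gradings $\mu_1,\mu_2$ of Proposition 1, and put $f_i=\varphi\circ\mu_i(p)^{-1}$. The degrees of $M\otimes M$ are at most $2n\leq p-2$. By the uniqueness in (ii), we have $N(M\otimes M)=N(M)\otimes N(M)$ for either grading. By (ii) and (iii), the Wach module of $\Lambda_i$ is $N(M)$, formed using $\mu_i$. Its tensors are the $S$-linear extensions of those of $M$. Indeed, these extensions are morphisms by Lemma 2, and a morphism is determined by its reduction modulo $\pi$, by (i).

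Fix $m\geq1$. By (i), the tensor structure $\Lambda_i/p^m$ is the set of fixed points in $W_m(\Omega)\otimes_W M$ of
$$\Phi_i=(\varphi\otimes f_i)\circ\mu_i(\eta),\qquad \eta=\varphi^{-1}(\xi)\in W(\Omega)^* .$$
Using Witt coordinates, we regard the automorphisms of the tensor structure $W_m(\Omega)\otimes M$ as the points of a reduced algebraic group ${\cal G}$ over $\Omega$. We claim that
$$\Phi_1^{-1}\Phi_2=\mu_1(\eta)^{-1}\,w\,\mu_2(\eta),\qquad w=f_1^{-1}f_2=\mu_1(p)\mu_2(p)^{-1},$$
lies in the identity component ${\cal G}^0$. The two outer factors lie in images of the connected group $W_m(\Omega)^*$. The first expression for $w$ shows that it is an automorphism of $M$. The second shows that it acts trivially on the graded pieces of the increasing filtration common to $\mu_1$ and $\mu_2$. So $w-1$ strictly lowers the $\mu_1$-degree. Hence $\mu_1(t)^{-1}w\mu_1(t)$ is polynomial in $t$, with value $1$ at $t=0$. Taking for $t$ the Teichm\"uller representatives, we get a morphism from the affine line to ${\cal G}$ joining $1$ to $w$. This proves the claim.

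Conjugation by $\Phi_1$ is a bijective endomorphism of ${\cal G}^0$ with zero differential. By Lang's theorem there is an $h\in{\cal G}^0$ with
$$\Phi_2\Phi_1^{-1}=h^{-1}\Phi_1h\Phi_1^{-1},$$
that is, $\Phi_2=h^{-1}\Phi_1h$. Thus $\Lambda_1/p^m\simeq\Lambda_2/p^m$. As $m$ varies, these isomorphisms form an inverse system of nonempty finite sets. Its limit is nonempty, and the theorem follows.

\section{Arbitrary liftings: proof of Theorem 3}

For a lifting $X$, write $\Lambda(X)$ for the graded ring $H^*(X(\C),\Z)$ together with its Chern classes. Tate twists are trivialized by the roots of unity $e^{2\pi i/m}$, which we view in $\bK$ through the fixed embedding. For $\ell\neq p$, base change shows that $\Lambda(X)\otimes\Z_\ell$ is independent of $X$.

\begin{lem}
There are finitely many possibilities for $\Lambda(X)\otimes\Z_p$ up to isomorphism.
\end{lem}

{\em Proof.} Let $A$ be a hull for the deformations of $Y$, without polarization. It is a quotient of a power series ring over $W$ and carries a smooth proper formal family. The formal completion of any lifting is pulled back from this family. Pass to rigid generic fibers and extend scalars to the completion of $\bK$. We obtain a smooth proper morphism ${\cal Y}\ra{\cal S}$ of rigid spaces, such that the generic fiber of every lifting occurs as the fiber at a classical point.

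The space ${\cal S}$ has finitely many connected components. Indeed, the normalization of the reduced $W$-flat quotient of $A$ is a finite product of normal domains, each with connected generic fiber (\cite{dJ}, Lemma 7.3.5). A connected rigid space has finitely many geometric connected components (\cite{Co}, \S3.2).

The higher direct images of $\Z/p$ under a smooth proper morphism of rigid spaces over a $p$-adic field are local systems (\cite{SW}, Theorem 10.5.1). By d\'evissage the same is true for $\Z/p^m$. Their stalks at the points given by liftings are the \'etale cohomology groups of the algebraic fibers \cite{Hu}. Apply this to ${\cal Y}$ and to the projectivization of its relative tangent bundle. Cup products, pull-back to the projective bundle, reduction of coefficients and the class $c_1(\cO(1))$ are all morphisms of local systems. On a fiber, they determine the Chern classes through the projective bundle relation.

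So if two liftings $X,X'$ give points on the same component of ${\cal S}$, then for each $m$ the systems of rings $H^*(X(\C),\Z/p^j)_{j\leq m}$ and $H^*(X'(\C),\Z/p^j)_{j\leq m}$ are isomorphic, compatibly with Chern classes. The sets of such isomorphisms are finite. Passing to the inverse limit, we get $\Lambda(X)\otimes\Z_p\simeq\Lambda(X')\otimes\Z_p$.
\bigskip

We may therefore restrict to liftings for which $\Lambda(X)\otimes\Z_\ell$ is in a fixed isomorphism class for every prime $\ell$. Choose one of them, and let $G$ be the automorphism group of $\Lambda(X)\otimes\Q$. It is a linear algebraic group over $\Q$. By Borel and Serre (\cite{BS}, Th\'eor\`eme 7.1), the map
$$H^1(\Q,G)\ra\prod_\ell H^1(\Q_\ell,G)$$
has finite fibers. Hence there are finitely many possibilities for $\Lambda(X)\otimes\Q$.

Fix one of these, and again call its automorphism group $G$. The isomorphism classes of lattices in it with the prescribed completions form a double coset space $G(\Q)\backslash G({\bf A}_f)/{\cal K}$, with ${\cal K}$ compact open. This set is finite (\cite{Bo}, Theorem 5.1). So $\Lambda(X)$ modulo torsion has finitely many isomorphism classes. The torsion subgroup is a fixed finite graded group, and the products and Chern classes can be lifted across it in only finitely many ways. This proves the first assertion.

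For the second, recall Sullivan's theorem: the simply connected compact K\"ahler manifolds of a given complex dimension at least three, with given integral cohomology ring and Pontryagin classes, form finitely many diffeomorphism types (\cite{Su}, Theorem 12.5; see also \cite{KT}). The Pontryagin classes are polynomials in the Chern classes, so the proof is complete.

\section{A ramified example: proof of Theorem 4}

Choose a finite Galois extension $K'/K$, with ring of integers $R$, and an elliptic curve $E/R$ having an endomorphism $\alpha$ with $\alpha^2=-p$. This is possible because elliptic curves with complex multiplication have potentially good reduction. On the Lie algebra, $\alpha$ acts by a square root of $-p$, which does not lie in $K$. Let $\tau\in\Gal(K'/K)$ change its sign. Since $\tau$ acts trivially on $k$, the pairs $(E,\alpha)$ and $(E^\tau,\alpha^\tau)$ have the same special fiber. Put
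$$A_1=E\times E,\qquad A_2=E\times E^\tau,$$
with the product principal polarizations and the diagonal actions of $\Z[\alpha]$, and let $B_i=A_i\times A_i$.

Choose positive definite Hermitian $2\times2$ matrices $h_1=1,h_2,h_3,h_4$ over $\Z[\alpha]$ which span all Hermitian matrices over $\Q$. Each $h_j$ defines a polarization of $B_i$. Pulling back the Poincar\'e bundle along its graph gives an ample line bundle $L_j$. Let $Z_i$ be the fiber product over $B_i$ of the four bundles $\bP(\cO\oplus L_j)$. Then $Z_1$ and $Z_2$ have relative dimension $8$ and the same polarized special fiber.

\begin{lem}
The graded algebras $H^*(Z_1(\C),\R)$ and $H^*(Z_2(\C),\R)$ are not isomorphic.
\end{lem}

{\em Proof.} We drop the index $i$. Let $\Lambda$ be the subalgebra generated by $H^1$. It is the exterior algebra $H^*(B(\C),\R)$. Put $\omega_j=c_1(L_j)$. Completing the square in the projective bundle relations gives
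$$H^*(Z(\C),\R)=\Lambda[x_1,\ldots,x_4]/(x_j^2-\omega_j^2).$$
Suppose that $y=a+\sum t_jx_j$, with $a\in\Lambda^2$, is not in $\Lambda$, but that $y^2\in\Lambda$. Expanding the square, we see that $a=0$ and that exactly one $t_j$ is nonzero. So the four lines $\R\omega_j^2\subset\Lambda^4$ are determined by the graded algebra. The same is then true of the Lie algebra $\mathfrak g\subset\mathfrak{gl}(H^1)$ which annihilates them.

Each $\omega_j$ is a symplectic form in eight variables, so multiplication by it is injective on $\Lambda^2$. Hence $\mathfrak g$ is the annihilator of the $\omega_j$ themselves. Dually, it consists of the endomorphisms of $H_1(B(\C),\R)$ which annihilate $\omega_1$ and commute with the $h_j$. The $h_j$ generate the real algebra $M_2(\R[\alpha])$. Thus $\mathfrak g$ is the Lie algebra of $\R[\alpha]$-linear endomorphisms of $H_1(A(\C),\R)$ which annihilate the Riemann form.

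On each elliptic factor, $\alpha/\sqrt p$ is plus or minus the complex structure. The two signs agree for $A_1$ and differ for $A_2$. Therefore $\mathfrak g$ is $\mathfrak u(2)$ in the first case and $\mathfrak u(1,1)$ in the second, and these are not isomorphic.
\bigskip

To make the example simply connected, embed the common special fiber of the $Z_i$ in $\bP^{30}$ by general sections of a high power of the polarization. These sections lift, and give embeddings $Z_i\subset\bP^{30}_R$ with the same reduction. Let $X_i$ be the blow-up of $\bP^{30}_R$ along $Z_i$. The $X_i$ are simply connected polarized liftings of one polarized variety. By Lemma 4 it remains to show that the real cohomology algebra of $X=X_i(\C)$ determines that of $Z=Z_i(\C)$.

Let $h$ be the hyperplane class, $j:\Delta\ra X$ the exceptional divisor, $\delta$ its class, and $e=j^*\delta$. Since $Z$ has codimension $22$, in degrees at most $42$ we have
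$$H^*(\Delta)=H^*(Z)[e],\qquad H^*(X)=\R[h]\oplus j_*H^*(\Delta),$$
with $j_*$ injective. The products satisfy
$$j_*a\cdot j_*b=j_*(eab),\qquad h\cdot j_*a=j_*(ha),$$
and $h^9$ vanishes on $Z$. All the computations below stay in this range of degrees.

The class $(sh+t\delta)^9$ annihilates $H^3(X)=j_*H^1(Z)$ exactly when $t=0$. So the line $\R h$ is intrinsic. In degrees at most $18$, the annihilator $I$ of $h^9$ is $j_*H^*(\Delta)$, and its part of degree two is $\R\delta$. The rule
$$\delta\cdot(x\circ y)=xy$$
defines a product on $I$, with degrees lowered by two, which recovers that of $H^*(\Delta)$ in degrees at most $16$. Rescaling $\delta$ does not change its isomorphism class. Finally, the quotient $I/\delta I$ in these degrees is $H^*(\Delta)/(e)=H^*(Z)$. This finishes the proof.

\end{document}
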